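\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Prob}[Th]{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Criteria for tangency to Schubert varieties]{Criteria for tangency to Schubert varieties via root partitions, subwords, and characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
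The Zariski tangent spaces of Schubert varieties were described by Lakshmibai and Seshadri in type $A$ and by Lakshmibai in the other classical types. We give a combinatorial description for every complex semisimple group and at every torus-fixed point. In simply laced types, a root direction is tangent exactly when the transverse slice has no equation of that weight, and this can be tested by deleting letters from a reduced word. The proof constructs coordinates in which the nonzero entries of the Jacobian at a fixed point are predicted by weights, as they are for positroid varieties in the work of Billey and Weaver. The other types follow by folding.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textit{Schubert varieties} are the closures $X_w=\overline{BwB}/B$ of the Borel orbits in a flag variety $G/B$. Their singularities connect representation theory with the combinatorics of the Weyl group $W$; see \cite{AB,BL,WY} for surveys. This paper computes the most basic local invariant, the Zariski tangent space. Throughout, $G$ is a simply connected semisimple group over $\C$, with maximal torus $T\subset B$, positive roots $\Phi^+$, and longest element $w_0\in W$.

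Each $B$-orbit in $X_w$ contains a $T$-fixed point $xB$ with $x\le w$, so it is enough to work at these points. Put
\[
\Phi_x=\{\gamma\in\Phi^+ : s_\gamma x>x\}.
\]
The space $T_x(G/B)$ is the direct sum of the tangent space to the orbit $BxB/B$ and the root spaces $\g_{-\gamma}$ for $\gamma\in\Phi_x$. Hence $T_xX_w$ is determined by the set
\[
\Tan(x,w)=\{\gamma\in\Phi_x : \g_{-\gamma}\subset T_xX_w\},
\]
and its dimension is $\ell(x)+\#\Tan(x,w)$.

Lakshmibai and Seshadri proved in 1984 that in type $A$ we have $\gamma\in\Tan(x,w)$ if and only if $s_\gamma x\le w$ \cite{LS}. This fails in general, already in type $D_4$. Lakshmibai found separate rules for types $B$, $C$, and $D$ \cite{L00}. For arbitrary $G$, Polo reduced the question to whether a given vector lies in a Demazure module \cite{Po}. Kumar \cite{Ku} and Carrell--Kuttler \cite{CK} gave smoothness criteria, which do not determine the tangent space at every singular point. Graham and Kreiman settled the case of roots that are not sums of other roots in $\Phi_x$ \cite{GK}. To our knowledge, no complete combinatorial rule was known in types $E_6$, $E_7$, $E_8$, or $F_4$.

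Our approach comes from the work of Billey and Weaver on positroid varieties \cite{BW}. These varieties are cut out by Pl\"ucker coordinates. Billey and Weaver evaluate the Jacobian of these equations at a $T$-fixed point and find that an equation contributes exactly when its weight differs from that of the point by a root. The tangent space is then found by counting neighbors in a Johnson graph. For a general group, weight spaces have large dimension, and an equation of the correct weight may have zero derivative. Our first theorem provides coordinates for which this does not happen.

Let $V(\lambda)$ be the irreducible module of highest weight $\lambda$. Let $v_x$ be an extremal vector of weight $x\lambda$, and let $V_w(\lambda)$ be the \textit{Demazure module}, the span of $Bv_w$. Write $U=U(\mathfrak n^-)$, let $U_\nu$ be its part of weight $-\nu$, and choose $0\ne f_\gamma\in\g_{-\gamma}$.

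\begin{Th}\label{thm:jac}
Let $G$ be simply laced and $\lambda$ dominant. Then $V(\lambda)$ has a basis $\BB(\lambda)$ of weight vectors, with dual coordinates $p_b$, such that the following hold.
\begin{enumerate}
\item[(a)] Every $V_w(\lambda)$ is spanned by a subset of $\BB(\lambda)$.
\item[(b)] Let $x\in W$ and $\gamma\in\Phi^+$, and let $b\in\BB(\lambda)$ have weight $x\lambda-\gamma$. Then either $p_b(f_\gamma v_x)\neq0$, or $p_b$ vanishes on all of $Uv_x$.
\end{enumerate}
\end{Th}

The number $p_b(f_\gamma v_x)$ is the entry of the Jacobian at $xB$ in row $b$ and column $\gamma$. Thus Theorem~\ref{thm:jac} turns tangency into a counting problem. We state the answer in terms of subwords.

\begin{Def}\label{def:adm}
Fix a reduced word $xw_0=s_{i_1}\cdots s_{i_m}$. The roots $\beta_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j})$ are the elements of $\Phi_x$. A \textit{root partition} of $\nu$ is an expression $\nu=\sum_j a_j\beta_j$ with integers $a_j\ge0$. It is \textit{$w$-admissible} if, after deleting the letters in all positions $j$ with $a_j>0$, the remaining word contains a reduced word for $ww_0$ as a subword.
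\end{Def}

\begin{Ex}\label{ex:D4}
In type $D_4$ with central node $2$, take $xw_0=s_2\,s_1s_3s_4\,s_2\,s_1s_3s_4\,s_2$. The highest root is $\theta=\beta_5$, and its root partitions are
\[
\beta_5,\qquad \beta_1+\beta_9,\qquad \beta_2+\beta_6,\qquad \beta_3+\beta_7,\qquad \beta_4+\beta_8 .
\]
The last three delete all copies of $s_1$, $s_3$, and $s_4$, respectively, and none deletes all copies of $s_2$. So all five are admissible exactly when $ww_0\in\{e,s_2\}$. In contrast, $s_\theta x\le w$ holds only when $ww_0=e$.
\end{Ex}

Let $I_{x,w}$ be the ideal of the slice $X_w\cap B^-xB/B$ in the coordinate ring of the opposite cell $B^-xB/B$. This is a polynomial ring with one variable $z_\beta$ of degree $\beta$ for each $\beta\in\Phi_x$.

\begin{Th}\label{thm:main}
Let $G$ be simply laced, $x\le w$, and $\gamma\in\Phi_x$. Fix a regular dominant weight $\lambda$ and a reduced word for $xw_0$. The following are equivalent.
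\begin{enumerate}
\item The root $\gamma$ lies in $\Tan(x,w)$.
\item The space $U_\gamma v_x$ is contained in $V_w(\lambda)$.
\item Every element of weight $x\lambda-\gamma$ in the opposite Demazure crystal $\mathcal B^x(\lambda)$ lies in the Demazure crystal $\mathcal B_w(\lambda)$.
\item The ideal $I_{x,w}$ has no nonzero element of degree $\gamma$.
\item Every root partition of $\gamma$ is $w$-admissible.
\end{enumerate}
\end{Th}

The simply laced hypothesis is needed; see Example~\ref{ex:C3}. However, every other simple group $G$ is the fixed subgroup of a diagram automorphism of a simply laced group $\wt G$. The pairs $(\wt G,G)$ have types
\begin{equation}\label{eq:pairs}
(A_{2n-1},C_n),\qquad (D_{n+1},B_n),\qquad (E_6,F_4),\qquad (D_4,G_2).
\end{equation}
We mark objects attached to $\wt G$ with a tilde, so $W\subset\wt W$ and $G/B\subset\wt G/\wt B$.

\begin{Th}\label{thm:fold}
For each pair in \eqref{eq:pairs} and each $w\in W$, we have $X_w=\wt X_w\cap G/B$ as schemes. Consequently, let $x\le w$ and $\gamma\in\Phi_x$, and let $\wt\gamma$ be any root of $\wt G$ restricting to $\gamma$. Then $\gamma\in\Tan(x,w)$ if and only if every root partition of $\wt\gamma$, computed in $\wt W$, is $w$-admissible.
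\end{Th}

Theorems~\ref{thm:main} and~\ref{thm:fold} determine $T_xX_w$ in every finite type. They also cover Schubert varieties in $G/P$, whose preimages in $G/B$ are Schubert varieties, and Richardson varieties, which are scheme-theoretic intersections of a Schubert variety with an opposite one.

Two earlier results are especially close to Theorem~\ref{thm:main}. When $\gamma$ has only one root partition, Part (5) is the criterion of \cite{GK}, which was also read from the character of the local ring. When $x=e$, Part (2) says that a weight has the same multiplicity in $V_w(\lambda)$ and in $V(\lambda)$. Criteria of this kind at the identity were announced by Lakshmibai \cite{L95} and proved by her for classical groups \cite{L00}. We also attribute to that work the plan of expanding a root vector in a basis adapted to Demazure modules. The main new step here is to obtain the required nonvanishing from a characteristic cycle, for all simply laced types and all fixed points at once.

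Section~\ref{sec:back} collects the results that we quote. Section~\ref{sec:basis} constructs the basis. Section~\ref{sec:jac} proves Theorems~\ref{thm:jac} and~\ref{thm:main}, and Section~\ref{sec:fold} proves Theorem~\ref{thm:fold}. We end with examples and open problems.

\section{Background}\label{sec:back}

\subsection{Slices and subwords}

Let $N$ and $N^-$ be the unipotent radicals of $B$ and $B^-$. Put $C^x=N^-xB/B$ and $Y_{x,w}=X_w\cap C^x$, and let $\Omega_x=xN^-B/B$ be the open chart around $xB$. By \cite[Lemma A.4]{KL}, the action map gives $T$-equivariant isomorphisms
\begin{equation}\label{eq:KL}
(N\cap xN^-x^{-1})\times C^x\cong\Omega_x,\qquad (N\cap xN^-x^{-1})\times Y_{x,w}\cong X_w\cap\Omega_x .
\end{equation}
Therefore $\gamma\in\Tan(x,w)$ if and only if the monomial $z_\gamma$ occurs in no element of $I_{x,w}$.

Knutson showed that $Y_{x,w}$ degenerates $T$-equivariantly to the Stanley--Reisner scheme of a subword complex. We need only the resulting Hilbert function.

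\begin{Th}[\cite{Kn}]\label{thm:hilb}
The dimension of the degree $\nu$ part of $\C[Y_{x,w}]$ is the number of $w$-admissible root partitions of $\nu$.
\end{Th}

To match conventions, note that the Chevalley involution identifies $Y_{x,w}$ with the intersection of $\overline{B^-ww_0B}/B$ and the cell $Bxw_0B/B$.

\subsection{Demazure modules}

Write $f_i=f_{\alpha_i}$. The annihilator in $U$ of the highest weight vector $v_e$ is $\sum_i Uf_i^{\langle\lambda,\alpha_i^\vee\rangle+1}$. For a word $\mathbf i=(i_1,\dots,i_\ell)$, let $U(\mathbf i)$ be the span of the monomials $f_{i_1}^{a_1}\cdots f_{i_\ell}^{a_\ell}$. If $\mathbf i$ is a reduced word for $w$, then $V_w(\lambda)=U(\mathbf i)v_e$. The spaces $V_w(\lambda)$ and $Uv_x$ are spanned by the subsets of the global crystal basis indexed by $\mathcal B_w(\lambda)$ and $\mathcal B^x(\lambda)$, respectively \cite{Ka}.

We use two theorems of Ramanathan; see \cite[Chapters 2 and 3]{BK}. Scheme-theoretic intersections of Schubert varieties are reduced. Also, in any embedding $G/P\subset\mathbb P(V(\lambda))$, a Schubert variety is cut out of $G/P$, as a scheme, by linear forms. The second theorem gives Polo's criterion \cite{Po}: for regular dominant $\lambda$,
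\begin{equation}\label{eq:polo}
\gamma\in\Tan(x,w)\iff f_\gamma v_x\in V_w(\lambda).
\end{equation}

\subsection{Characteristic cycles}

A constructible function $\varphi$ on a smooth variety $E$ has a \textit{characteristic cycle} $\CC(\varphi)$, which is a linear combination of conormal varieties in $T^*E$. The map $\CC$ is a linear isomorphism, and it sends the local Euler obstruction of a subvariety to its conormal variety, up to sign. We write $|\CC(\varphi)|$ for the support. We need three properties.
\begin{enumerate}
\item[(C1)] Let $p$ be a proper map of smooth varieties, and let $p_*$ be integration along its fibers with respect to Euler characteristic. If $(m,\eta)\in|\CC(p_*\varphi)|$, then $(y,p^*\eta)\in|\CC(\varphi)|$ for some $y\in p^{-1}(m)$.
\item[(C2)] Up to sign, $\CC$ commutes with external products and with pullback by smooth maps.
\item[(C3)] Let $h$ be a nonzero regular function on an irreducible $E$, and let $O=\{h\ne0\}$. Let $\mathcal X\subset T^*E\times\C$ be the closure of $\{(m,\,s\,d\log h(m),\,s): m\in O,\ s\ne0\}$. Then $\CC(1_O)$ is, up to sign, the cycle of the scheme-theoretic fiber of $\mathcal X$ over $s=0$.
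\end{enumerate}
For (C1) and (C2), see \cite[Chapter IX]{KS}. Property (C3) is Ginsburg's theorem on open embeddings \cite{Gi}; see also \cite{SV}.

\subsection{Quivers}\label{sub:quiver}

Let $G$ be simply laced, and let $Q$ be an orientation of its Dynkin diagram. For $\nu=\sum\nu_i\alpha_i$ with $\nu_i\ge0$, let $E_\nu$ be the space of representations of $Q$ on the graded space $\C^\nu$. The group $G_\nu=\prod GL_{\nu_i}$ acts on $E_\nu$ with finitely many orbits. By Gabriel's theorem, the indecomposable representations correspond to the positive roots. For $\gamma\in\Phi^+$, the indecomposable has only scalar endomorphisms, and its orbit $O_\gamma$ is open in $E_\gamma$.

The invariant functions on the spaces $E_\nu$ form an algebra with product
\[
(\varphi\psi)(M)=\int_{M'\subset M}\varphi(M/M')\,\psi(M')\,d\chi .
\]
Let $S_i$ be the simple representation at vertex $i$. By work of Ringel, Schofield, Lusztig, and Riedtmann \cite{Lu,Ri}, the assignment $f_i\mapsto 1_{S_i}$ identifies $U$ with this algebra. Under this identification, $f_\gamma$ is a nonzero multiple of $1_{O_\gamma}$.

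The trace pairing identifies a covector on $E_\nu$ with a collection of maps along the reversed arrows. Let $\Lambda_\nu\subset T^*E_\nu$ be the union of the conormal bundles of the orbits. Its points are the modules of dimension $\nu$ over the preprojective algebra, which we simply call \textit{modules}. It has pure dimension $\dim E_\nu$. Write $\Irr\Lambda_\nu$ for its set of irreducible components.

For $Z\in\Irr\Lambda_\nu$, let $\varepsilon_i(Z)$ and $\varepsilon_i^*(Z)$ be the dimensions of $\Hom(M,S_i)$ and $\Hom(S_i,M)$ for a general $M\in Z$.

\begin{Th}[{\cite[\S12]{Lu}, \cite[\S5]{KSa}}]\label{thm:crystal}
For each $i$ and each $n\ge0$, there is a bijection
\[
\{Z\in\Irr\Lambda_\nu:\varepsilon_i^*(Z)=n\}\longrightarrow\{Z'\in\Irr\Lambda_{\nu-n\alpha_i}:\varepsilon_i^*(Z')=0\}
\]
under which the quotient of a general $M\in Z$ by its submodule $S_i^{\oplus n}$ is a general module of $Z'$. The same holds for $\varepsilon_i$, using the kernel of the surjection $M\to S_i^{\oplus n}$.
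\end{Th}

\section{The Conormal Basis}\label{sec:basis}

In this section and the next, $G$ is simply laced.

\begin{Def}
For $Z\in\Irr\Lambda_\nu$, let $b_Z\in U_\nu$ be the invariant function with $\CC(b_Z)=[Z]$. These elements form the \textit{conormal basis} of $U$.
\end{Def}

This basis goes back to Lusztig, and the lemmas in this section adapt known arguments. Lemma~\ref{lem:supp} is the estimate of \cite[\S13]{Lu}. Lemmas~\ref{lem:word} and~\ref{lem:ext} are analogs of results of Savage \cite{Sa} and Kashiwara \cite{Ka} for other bases. We give proofs because we need them for this particular basis.

\begin{Lemma}\label{lem:supp}
If $b_Z$ occurs in the product $b_{Z'}b_{Z''}$, then every module in $Z$ has a submodule in $Z''$ with quotient in $Z'$.
\end{Lemma}

\begin{proof}
Let $\nu'$ and $\nu''$ be the dimension vectors of $Z'$ and $Z''$, and let $\nu=\nu'+\nu''$. Fix a graded subspace $K\subset\C^\nu$ of dimension $\nu''$, with stabilizer $P\subset G_\nu$. Let $F\subset E_\nu$ consist of the representations preserving $K$, and let $r:F\to E_{\nu'}\times E_{\nu''}$ record the quotient and the subrepresentation. The map $p:G_\nu\times^PF\to E_\nu$ is proper. We have $b_{Z'}b_{Z''}=p_*\psi$, where $\psi[g,M]=(b_{Z'}\boxtimes b_{Z''})(r(M))$.

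Let $(M,\eta)\in Z$. By (C1), $p^*\eta$ lies in $|\CC(\psi)|$ at some point over $M$. After translating by $G_\nu$, we may take this point to be $[1,M]$. Pull back to $G_\nu\times F$ and apply (C2). This shows that $\eta|_F=r^*(\eta',\eta'')$ for a covector $(\eta',\eta'')$ at $r(M)$ lying in $Z'\times Z''$. In particular, $\eta$ annihilates
\[
\ker r=\bigoplus_{i\to j}\Hom(\C^{\nu_i}/K_i,\,K_j).
\]
Under the trace pairing, this says that the reversed arrows preserve $K$. So $K$ is a submodule. The maps induced on $\C^\nu/K$ and on $K$ are $\eta'$ and $\eta''$.
\end{proof}

\begin{Lemma}\label{lem:perfect}
Fix $i$ and $n\ge0$.
\begin{enumerate}
\item[(a)] The space $Uf_i^n$ is spanned by the $b_Z$ with $\varepsilon_i^*(Z)\ge n$.
\item[(b)] If $Z\mapsto Z'$ in Theorem~\ref{thm:crystal}, then $b_{Z'}f_i^n\equiv c\,b_Z \pmod{Uf_i^{n+1}}$ for some $c\ne0$.
\end{enumerate}
The same statements hold for left multiplication, with $\varepsilon_i$ in place of $\varepsilon_i^*$.
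\end{Lemma}

\begin{proof}
The variety $\Lambda_{n\alpha_i}$ is the single point $S_i^{\oplus n}$. So Lemma~\ref{lem:supp} shows that $Uf_i^n$ lies in the span in (a). By Theorem~\ref{thm:crystal}, the number of $Z\in\Irr\Lambda_\nu$ with $\varepsilon_i^*(Z)\ge n$ is $\#\Irr\Lambda_{\nu-n\alpha_i}=\dim U_{\nu-n\alpha_i}$. Since $U$ is a domain, this equals $\dim U_{\nu-n\alpha_i}f_i^n$, and (a) follows.

Suppose $b_Y$ occurs in $b_{Z'}f_i^n$ and $\varepsilon_i^*(Y)=n$. A general module of $Y$ has exactly one submodule isomorphic to $S_i^{\oplus n}$. By Lemma~\ref{lem:supp}, the quotient lies in $Z'$. Hence $Y=Z$, which gives the congruence. If $c=0$, then $b_{Z'}\in Uf_i$, which contradicts (a) because $\varepsilon_i^*(Z')=0$. The proof for left multiplication exchanges submodules and quotients.
\end{proof}

\begin{Lemma}\label{lem:word}
For every word $\mathbf i=(i_1,\dots,i_\ell)$, the space $U(\mathbf i)$ is spanned by a subset of the conormal basis.
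\end{Lemma}

\begin{proof}
Say that a module has \textit{type} $\mathbf i$ if it has a filtration $M=M_0\supset\cdots\supset M_\ell=0$ in which each $M_{k-1}/M_k$ is a direct sum of copies of $S_{i_k}$. This condition is closed, since flag varieties are complete, and it passes to submodules. Let $\mathcal Z(\mathbf i)$ be the set of components all of whose modules have type $\mathbf i$. By Lemma~\ref{lem:supp}, $U(\mathbf i)$ lies in the span of the $b_Z$ with $Z\in\mathcal Z(\mathbf i)$.

We show that each such $b_Z$ lies in $U(\mathbf i)$. We use induction on $\ell$, the case $\ell=0$ being clear. For a fixed dimension vector, we use descending induction on $n=\varepsilon_{i_1}(Z)$. Put $\mathbf i'=(i_2,\dots,i_\ell)$. For a general $M\in Z$, the kernel of $M\to S_{i_1}^{\oplus n}$ lies in $M_1$, so it has type $\mathbf i'$. Thus the component $Z'$ given by Theorem~\ref{thm:crystal} lies in $\mathcal Z(\mathbf i')$, and $f_{i_1}^nb_{Z'}\in U(\mathbf i)$ by induction on $\ell$.

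By Lemma~\ref{lem:perfect}, this product is $c\,b_Z$ with $c\neq0$, plus a combination of elements $b_Y$ with $\varepsilon_{i_1}(Y)>n$. Each such $Y$ lies in $\mathcal Z(\mathbf i)$ by the first paragraph, so $b_Y\in U(\mathbf i)$ by the descending induction. Hence $b_Z\in U(\mathbf i)$.
\end{proof}

By Lemma~\ref{lem:perfect}(a), the annihilator of $v_e\in V(\lambda)$ is spanned by a subset of the conormal basis. So the nonzero vectors $b_Zv_e$ are distinct and form a basis of $V(\lambda)$. We call it $\BB(\lambda)$.

\begin{Lemma}\label{lem:ext}
For every $x\in W$, each nonzero vector $b_Zv_x$ is a scalar multiple of an element of $\BB(\lambda)$, and different components $Z$ give different elements.
\end{Lemma}

\begin{proof}
This holds for $x=e$. Otherwise, write $x=s_iy$ with $y<x$, and put $n=\langle y\lambda,\alpha_i^\vee\rangle$. Then $v_x$ is a nonzero multiple of $f_i^nv_y$, and $f_i^{n+1}v_y=0$. If $\varepsilon_i^*(Z')>0$, then $b_{Z'}\in Uf_i$, so $b_{Z'}v_x=0$. If $\varepsilon_i^*(Z')=0$, then Lemma~\ref{lem:perfect}(b) gives $b_{Z'}v_x=c\,b_Zv_y$ with $c\ne0$, where $Z'\mapsto Z$ is injective. The claim follows by induction on $\ell(x)$.
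\end{proof}

\section{The Jacobian at $T$-fixed Points}\label{sec:jac}

We now show that a root vector involves every basis element of its weight. The proof uses two known features of the open orbit $O_\gamma$. Its complement is a hypersurface, studied by Buchweitz and Mond \cite{BM}. Also, the dimension count below is a special case of Crawley-Boevey's flatness criterion for the moment map \cite{CB}.

\begin{Prop}\label{prop:full}
Let $\gamma\in\Phi^+$, and write $f_\gamma=\sum_{Z\in\Irr\Lambda_\gamma}c_Z\,b_Z$. Then every $c_Z$ is nonzero.
\end{Prop}

\begin{proof}
Put $E=E_\gamma$, $O=O_\gamma$, and $H=G_\gamma/\C^*$. We must show that $|\CC(1_O)|=\Lambda_\gamma$. The group $H$ acts simply transitively on the open set $O$. So $d:=\dim E$ equals $\dim H$, and $O$ is affine. Hence $E\setminus O$ is the zero set of a squarefree polynomial $h_0$. This polynomial is semi-invariant because $H$ is connected.

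Each integer vector $\zeta$ with $\zeta\cdot\gamma:=\sum\zeta_i\gamma_i=0$ defines a character $\prod\det^{\zeta_i}$ of $H$. It therefore defines an invertible semi-invariant function on $O\cong H$, which we say has weight $\zeta$. No other positive root is proportional to $\gamma$. So we can choose such a function $h_1$ whose weight pairs nontrivially with every positive root $\beta\ne\gamma$. For large $k$, the function $h=h_0^kh_1$ is a polynomial with zero set $E\setminus O$, and its weight $\zeta$ still satisfies
\begin{equation}\label{eq:generic}
\zeta\cdot\beta\ne0\qquad\text{for all }\beta\in\Phi^+\setminus\{\gamma\}.
\end{equation}

Consider the closed set
\[
\mathcal X'=\Big\{(M,\eta,s)\in T^*E\times\C \;:\; \eta(\xi\cdot M)=s\sum_i\zeta_i\tr\xi_i\ \text{ for all }\xi\in\operatorname{Lie}H\Big\}.
\]
It is defined by $d$ equations in a space of dimension $2d+1$, so each of its components has dimension at least $d+1$. Its fiber over $s=0$ is $\Lambda_\gamma$, which has dimension $d$. Therefore the locus $s\ne0$ is dense in $\mathcal X'$.

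Let $(M,\eta,s)\in\mathcal X'$ with $s\ne0$. Let $\xi$ be the projection onto an indecomposable summand of $M$, of dimension $\beta$. Then $\xi\cdot M=0$, so $\zeta\cdot\beta=0$. By \eqref{eq:generic} we get $\beta=\gamma$, so $M\in O$. The vectors $\xi\cdot M$ for $\xi\in\operatorname{Lie}H$ then fill the tangent space at $M$, and the equations say exactly that $\eta=s\,d\log h(M)$.

Thus $\mathcal X'$ is the variety $\mathcal X$ of (C3). Its fiber over $0$ is supported on all of $\Lambda_\gamma$, so every component of $\Lambda_\gamma$ has positive multiplicity in that fiber. Now apply (C3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jac}]
Part (a) follows from Lemma~\ref{lem:word}, since $V_w(\lambda)=U(\mathbf i)v_e$. For (b), suppose that $p_b$ does not vanish on $Uv_x$. By weights, $p_b(b_Zv_x)\ne0$ for some $Z\in\Irr\Lambda_\gamma$. By Lemma~\ref{lem:ext}, there is only one such $Z$. Hence
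\[
p_b(f_\gamma v_x)=c_Z\,p_b(b_Zv_x),
\]
which is nonzero by Proposition~\ref{prop:full}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(1)\Leftrightarrow(2)\Leftrightarrow(3)$]
By Theorem~\ref{thm:jac}(a), $V_w(\lambda)$ is the common zero set of the coordinates $p_b$ with $b\notin V_w(\lambda)$. Assume (1). By \eqref{eq:polo}, the Jacobian entry $p_b(f_\gamma v_x)$ is zero for each such $b$. If $b$ has weight $x\lambda-\gamma$, then Theorem~\ref{thm:jac}(b) shows that $p_b$ vanishes on $U_\gamma v_x$. If $b$ has any other weight, this vanishing is automatic. So (2) holds.

Conversely, (2) implies (1) by \eqref{eq:polo}. Finally, $U_\gamma v_x$ is the weight space of $Uv_x$ of weight $x\lambda-\gamma$. So (3) is (2) written in the global crystal basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(1)\Leftrightarrow(4)\Leftrightarrow(5)$]
The ideal $I_{x,w}$ is homogeneous. If it has no nonzero element of degree $\gamma$, then the monomial $z_\gamma$ occurs in none of its elements. So (4) implies (1).

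Assume (1), and let $g\in I_{x,w}$ have degree $\gamma$. Use the projection in \eqref{eq:KL} to extend $g$ to a $T$-eigenfunction on $\Omega_x$ that vanishes on $X_w\cap\Omega_x$. The chart $\Omega_x$ is the nonvanishing locus of the extremal coordinate $p\in V(\lambda)^*$ dual to $v_x$. So for large $n$ the extension equals $\phi/p^n$, where $\phi\in V(n\lambda)^*$ is supported on the weight space of weight $nx\lambda-\gamma$. Since $X_w$ is irreducible and meets $\Omega_x$, the section $\phi$ vanishes on $X_w$, and hence on $V_w(n\lambda)$.

We have already shown that (1) implies (2), and this applies to the weight $n\lambda$. So $\phi$ vanishes on $U_\gamma v_x\subset V(n\lambda)$. By weights, it vanishes on all of $Uv_x$, which contains $N^-v_x$. Thus $g$ is zero on $C^x$, which proves (4).

The monomials of degree $\gamma$ in $\C[C^x]$ correspond to the root partitions of $\gamma$. By Theorem~\ref{thm:hilb}, the dimension of the degree $\gamma$ part of $I_{x,w}$ is the number of these partitions that are not $w$-admissible. So (4) and (5) are equivalent.
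\end{proof}

\section{Reduction to Simply Laced Groups}\label{sec:fold}

Let $G=\wt G^\sigma$ be as in \eqref{eq:pairs}, where $\sigma$ preserves a pinning of $\wt G$. We recall the standard facts about folding \cite{St}. The simple reflections of $W=\wt W^\sigma$ are the products $s=\prod_{i\in J}\wt s_i$ over the $\sigma$-orbits $J$ of nodes, and the factors commute. For $w\in W$, either all of these factors are right descents of $w$ or none is. Each fundamental weight of $\wt G$ restricts to a fundamental weight of $G$. The roots restricting to a root $\gamma$ of $G$ form one $\sigma$-orbit, and $f_\gamma$ is a sum of nonzero multiples of the vectors $f_{\wt\gamma}$ in that orbit.

The Bruhat order on $W$ is the restriction of the order on $\wt W$. Indeed, if $ws<w$, then the lifting property shows that in both groups $y\le w$ is equivalent to $\min(y,ys)\le ws$, and we may induct on $\ell(w)$.

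The next proof follows a strategy of Brion \cite{Br}, which studies a bad locus through the $\mathbb P^1$-fibrations of $G/B$. For a related result on affine Grassmannians, see Besson and Hong \cite{BH}.

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
Let $Z_w$ be the scheme $\wt X_w\cap G/B$. It is $B$-stable and has the same $T$-fixed points as $X_w$, so its support is $X_w$.

Bruhat order is detected by the maximal parabolic quotients \cite[Theorem 2.6.1]{BB}. So $\wt X_w$ is the intersection of the preimages of its images in the varieties $\wt G/\wt P$ with $\wt P$ maximal. By Ramanathan's theorems, $\wt X_w$ is therefore cut out as a scheme by sections of the fundamental line bundles. Restricting to $G/B$, we find that the ideal sheaf of $Z_w$ is a quotient of a direct sum of duals of fundamental line bundles.

We prove that $Z_w=X_w$ by descending induction on $\ell(w)$. The case $w=w_0$ is clear. Let $w\ne w_0$, and suppose that the kernel $\mathcal K$ of $\OO_{Z_w}\to\OO_{X_w}$ is nonzero. Its support $\Sigma$ is closed and $B$-stable. Let $X_y$ be an irreducible component of $\Sigma$. Since $y\ne w_0$, there is a simple reflection $s\in W$ with $ys>y$. Then $ysB\notin\Sigma$. Let $\pi:G/B\to G/P_s$ be the corresponding $\mathbb P^1$-bundle. Apart from $yB$, the fiber of $\pi$ through $yB$ lies in the cell $BysB/B$. So this fiber meets $\Sigma$ only in $yB$.

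\noindent\textbf{Case 1}: $ws<w$. Every factor $\wt s_i$ of $s$ is a descent of $w$, so $\wt X_w$ is a preimage from the corresponding partial flag variety of $\wt G$. Hence $Z_w$ is the preimage of a closed subscheme of $G/P_s$. Its nonreduced locus $\Sigma$ is then a union of fibers of $\pi$, a contradiction.

\noindent\textbf{Case 2}: $ws>w$. By induction, $Z_w\subset Z_{ws}=X_{ws}$. The variety $X_{ws}$ is a $\mathbb P^1$-bundle over $S=\pi(X_w)$. The ideal $\mathcal I$ of $Z_w$ in $X_{ws}$ is a quotient of a sum of line bundles of degree $0$ or $-1$ on the fibers. Since $R^2\pi_*=0$, we get $R^1\pi_*\mathcal I=0$. So the first map in
\[
\OO_S\longrightarrow\pi_*\OO_{Z_w}\longrightarrow\pi_*\OO_{X_w}
\]
is surjective. The composite is injective, because $S$ is reduced and $X_w\to S$ is onto. Hence the second map is injective, and $\pi_*\mathcal K=0$. On the other hand, $\Sigma$ is proper over $S$ and has a finite nonempty fiber over $\pi(yB)$. So it is finite over a neighborhood of that point, and $\pi_*\mathcal K\ne0$. This is again a contradiction.

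Thus $Z_w=X_w$, and so $T_xX_w=T_x\wt X_w\cap T_x(G/B)$. The space $T_x\wt X_w$ is $\sigma$-stable and is a sum of root spaces of $\wt G$. It therefore contains $f_\gamma$ if and only if it contains $f_{\wt\gamma}$. Now apply Theorem~\ref{thm:main} to $\wt G$.
\end{proof}

\section{Examples}

\begin{Ex}
Take type $E_6$ with Bourbaki's labeling, so that node $4$ is adjacent to nodes $2$, $3$, and $5$. We abbreviate $s_i$ to $i$. Let $xw_0$ be the reflection in the highest root $\theta$, with reduced word
\[
2\,4\,3\,5\,1\,6\,4\,2\,3\,5\;\,4\;\,5\,3\,2\,4\,6\,1\,5\,3\,4\,2 .
\]
The root partitions of $\theta$ are $\beta_{11}$ and $\beta_j+\beta_{22-j}$ for $1\le j\le10$. Put $u=ww_0$, and let $a=435435$ be the longest element of $\langle s_3,s_4,s_5\rangle$.

Suppose all the partitions are admissible. The cases $j=5,6$ show that $u$ uses neither $1$ nor $6$. Then $j=8$ gives $u\le s_2as_2$, and $j=1$ gives $u\not\ge243542$. These conditions leave the elements below one of
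\[
s_2a,\qquad as_2,\qquad 2354235 .
\]
Conversely, each of the eleven deletions leaves a reduced word for each of these three elements. So $\theta\in\Tan(x,w)$ exactly when $u$ lies below one of them. The type $A$ rule would allow only $u=e$.
\end{Ex}

\begin{Ex}\label{ex:C3}
Let $G=Sp_6$, with symplectic basis $e_{\pm1},e_{\pm2},e_{\pm3}$. Let $X_w$ consist of the isotropic flags whose plane meets $\langle e_1,e_2\rangle$ nontrivially, and take $x=e$. Near $x$, the plane is the graph of a $4\times2$ matrix with rows $3,-3,-2,-1$, and $X_w$ is the locus where this matrix has rank at most one. The minor in rows $3,-3$ is a nonzero equation of degree $\gamma=\epsilon_1+\epsilon_2$. However, the symmetric matrices of rank one supported in rows $-1,-2$ give points of $X_w$, and they span all symmetric matrices. So $\gamma\in\Tan(e,w)$. Thus (1) does not imply (4) in type $C_3$.
\end{Ex}

\section{Future Directions}

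Our proof is in characteristic zero, and we do not know whether the coefficients in Proposition~\ref{prop:full} can affect the answer modulo a prime.

\begin{Prob}
Decide whether $\Tan(x,w)$ is independent of the characteristic of the ground field.
\end{Prob}

The proof of Proposition~\ref{prop:full} uses that $Q$ has finite type.

\begin{Prob}
Find an analog of Theorem~\ref{thm:main} for Schubert varieties in affine flag varieties, including the imaginary root directions.
\end{Prob}

\begin{Prob}
Find a combinatorial formula for the multiplicities of the components of $\Lambda_\gamma$ in $\CC(1_{O_\gamma})$.
\end{Prob}

\end{document}
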